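\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Ball}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\title{Binary codes with a forbidden distance\\ of at least half the length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all sufficiently large $n$ and every even $d$ with $n/2\le d<n$, we determine the largest binary codes of length $n$ with no two words at distance $d$. In particular, the formula of Jiang and Yang for $(t-1)$-avoiding codes, which they proved for $n\ge(t+1)^2$, holds for large $n$ and even forbidden distance exactly when $n\ge3t-3$. The case $d=n/2$ proves Frankl's conjecture on the independence number of the orthogonality graph for all large $n$. A main step is a two-set Frankl--R\"odl theorem with the optimal exponent.
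\end{abstract}

\section{Introduction}

Let $Q_n=\{0,1\}^n$, with Hamming distance $d(x,y)$ and weight $|x|$. Let $m(n,d)$ be the largest size of a subset of $Q_n$ with no two words at distance $d$, where $1\le d\le n$. Put $V_N(r)=\sum_{0\le j\le r}\binom Nj$, which is $0$ for integers $r<0$. For odd $d$ it is elementary that $m(n,d)=2^{n-1}$, so let $d=2k$.

Writing $d=n-t+1$, these are the \emph{$(t-1)$-avoiding} codes. They include the \emph{$t$-intersecting} codes, that is, those of diameter less than $d$. By Kleitman's theorem \cite{Kl}, the largest $t$-intersecting code has size $2V_{n-1}(k-1)$.

\subsection*{Previous results}

Keevash, Lifshitz, Long and Minzer \cite{KLLM} proved that the avoiding and intersecting problems have the same answer over alphabets of size at least three, when $n$ is large in terms of $t$. Jiang and Yang \cite{JY} treated the binary case. They proved
\begin{equation}\label{eq:JY}
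m(n,2k)=2V_{n-1}(k-1)
\end{equation}
for $t=n-2k+1\ge3$ and $n\ge(t+1)^2$, and found the extremal codes. This covers distances within about $\sqrt n$ of $n$.

For $d=n/2$, Frankl conjectured that
\begin{equation}\label{eq:Frankl}
m(4k,2k)=4V_{4k-1}(k-1)
\end{equation}
for every $k$. The question was also raised by Galliard and Newman; see \cite{IT} for the history. Frankl \cite{F86} proved \eqref{eq:Frankl} when $k$ is a power of an odd prime, and Ihringer and Tanaka \cite{IT} proved it when $k$ is a power of two. The case $k=6$ was settled by computation \cite{IT}. For prime powers $k$ and $n<4k$, the same rank method gives $m(n,2k)\le2V_n(k-1)$.

Without arithmetic assumptions, Frankl and R\"odl \cite{FR} proved $m(n,2k)\le(2-\eps)^n$ when $2k/n$ is bounded away from $0$ and $1$. For the different regime of fixed $d$, see \cite{BCL} and its references.

\subsection*{New results}

For $\sigma\in\{0,1\}$, let $\iota_\sigma:Q_{n-1}\to Q_n$ append the bit that makes the weight congruent to $\sigma$ modulo $2$.

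\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that, whenever $n\ge n_0$ and $2k<n\le4k$,
\[
m(n,2k)=2V_{n-1}(k-1)+2V_{n-1}(n-1-3k).
\]
The extremal codes are exactly the sets $\iota_0(I(c_0))\cup\iota_1(I(c_1))$ with $c_0,c_1\in Q_{n-1}$, where
\[
I(c)=\{x\in Q_{n-1}: d(x,c)<k\text{ or }d(x,c)\ge3k\}.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Let $n\ge n_0$.
\begin{enumerate}
\item[(a)] If $t\ge2$ and $n-t+1=2k>0$, then \eqref{eq:JY} holds if and only if $n\ge3t-3$.
\item[(b)] If $n=4k$, then Frankl's conjecture \eqref{eq:Frankl} holds.
\end{enumerate}
\end{corollary}

Thus the quadratic range of \cite{JY} is replaced by the exact linear range. The constant $n_0$ does not depend on $k$ or $t$. We obtain it by compactness and do not compute it, so we make no claim about the finitely many cases with $n<n_0$.

We also determine the optimal exponent for two sets. Two consecutive distances are forbidden here because parity alone can exclude a single one. Write $H(p)=-p\ln p-(1-p)\ln(1-p)$.

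\begin{theorem}\label{thm:exp}
Let $0\le l<N$. If $A,B\subseteq Q_N$ and $d(x,y)\notin\{l,l+1\}$ for all $x\in A$, $y\in B$, then
\[
|A||B|\le\exp\left(2NH\Bigl(\frac{\max\{l,N-l\}}{2N}\Bigr)+o(N)\right),
\]
uniformly in $l$.
\end{theorem}

This bound is attained, up to the $o(N)$ term, by two balls of equal radius with equal or antipodal centres.

\subsection*{Method and credit}

Section~\ref{sec:exp} proves Theorem~\ref{thm:exp} and roughly locates the pairs that nearly attain it. As in \cite{FR}, we pass to unions and intersections of sections. We remove two coordinates at a time, and show that nothing is lost if they are uncorrelated. A penalised exponential tilt supplies nearly uncorrelated coordinates; Eldan \cite{El} also uses tilts to remove correlations. Section~\ref{sec:local} reduces the error to a factor $1+o(1)$ for pairs lying near one ball. The last two sections give the exact result.

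The parity reduction and the use of connected components are due to Jiang and Yang \cite{JY}. The one-coordinate inequality in Lemma~\ref{lem:stable} is of the kind used by Talagrand \cite{Ta}. Our stopping arguments are discrete forms of Ekeland's variational principle. Proving stability by undoing compressions follows Keevash and Long \cite{KL}.

\section{Preliminaries}

We identify words with their supports. The antipode of $x$ is $\bar x$, and $\bar X=\{\bar x:x\in X\}$. The ball of radius $r$ about $c$ is $\Ball_r(c)$; it is empty if $r<0$. The set of words within distance $1$ of $X$ is $\Gamma X$. A pair $(A,B)$ \emph{skips} $D$ if
\[
d(x,y)\notin\{D+1,D+2\}\qquad\text{for all }x\in A,\ y\in B.
\]

Asymptotic statements concern sequences of objects with $N\to\infty$, and we pass to subsequences when convenient. An estimate proved for every sequence holds uniformly, since it applies to a worst choice for each $N$. Throughout,
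\[
p\in[1/4,1/2]\text{ is fixed},\qquad q=1-p,\qquad z=p/q,
\]
and implied constants may depend on $p$.

Write $V=V_N$. The sequence $V(0),V(1),\dots$ is log-concave. Comparison with a geometric series, together with log-concavity, gives
\begin{equation}\label{eq:ratio}
\frac{V(a-1)}{V(a)}=\min\Bigl\{1,\frac a{N-a}\Bigr\}+o(1)\qquad(0\le a<N).
\end{equation}
If $a=pN+o(N)$, then $V(a)=e^{NH(p)+o(N)}$ and $\binom Na=(1-z+o(1))V(a)$. Put
\[
F_N(D)=V(\lfloor D/2\rfloor)V(\lceil D/2\rceil).
\]
By log-concavity, $V(a)V(b)\le F_N(D)$ for integers $a,b\ge0$ with $a+b\le D$. For $D=2pN+o(N)$ and fixed $i,j\ge0$, Pascal's identity and \eqref{eq:ratio} give
\begin{equation}\label{eq:F}
F_{N-i}(D-j)/F_N(D)\longrightarrow q^{2i}z^j.
\end{equation}
Extend $V$ to the reals by linear interpolation. It maps $[-1,N]$ bijectively onto $[0,2^N]$, and $V(s)+V(N-1-s)=2^N$.

We use four classical facts.
\begin{enumerate}
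\item[(T1)] (Kleitman \cite{Kl}; Frankl \cite{F17}.) If $N\ge2r+2$, a subset of $Q_N$ of diameter at most $2r$ has size at most $V(r)$, with equality only for balls of radius $r$.

\item[(T2)] (Harper's theorem, in the form of \cite{FF}, with one set replaced by its antipodal image.) If all distances between nonempty $X,Y\subseteq Q_N$ are at most $D$, then the same holds for two sets of sizes $|X|,|Y|$, each lying between two consecutive balls about $0$.

\item[(T3)] (Katona \cite{Ka}.) Suppose any two members of a family $\mathcal F$ of $h$-sets share at least $t$ elements, where $1\le t\le h$. For $h-t\le g\le h$, at least $|\mathcal F|\binom{2h-t}{g}/\binom{2h-t}{h}$ sets of size $g$ are contained in members of $\mathcal F$.

\item[(T4)] Let $a,b\ge1$ and $a+b\le N$. If families of densities $\alpha,\beta$ in $\binom{[N]}a,\binom{[N]}b$ are cross-intersecting, then
\begin{equation}\label{eq:hoffman}
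\alpha\beta\le\frac{ab}{(N-a)(N-b)}(1-\alpha)(1-\beta).
\end{equation}
This is the expander mixing lemma for the bipartite Kneser graph. Its squared normalised singular values are $\prod_{0\le i<j}\frac{(a-i)(b-i)}{(N-a-i)(N-b-i)}$, for $0\le j\le\min\{a,b\}$.
\end{enumerate}

\begin{lemma}\label{lem:harper}
Suppose all distances between nonempty $X,Y\subseteq Q_N$ are at most $D\le N-1$. Write $|X|=V(a-1+\alpha)$ and $|Y|=V(b-1+\beta)$, with integers $0\le a,b\le N$ and $\alpha,\beta\in(0,1]$. Then either $a+b\le D$, or else $a+b=D+1$, $a,b\ge1$, and \eqref{eq:hoffman} holds. Consequently:
\begin{enumerate}
\item[(a)] $V^{-1}(|X|)+V^{-1}(|Y|)\le D$, and $|X||Y|\le F_N(D+1)$;
\item[(b)] if $D=2pN+o(N)$, then $|X||Y|\le(1+o(1))F_N(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (T2), assume $\Ball_{a-1}(0)\subsetneq X\subseteq\Ball_a(0)$, and similarly for $Y$. If $ab=0$, then $a+b\le D$. Otherwise a word of weight $a$ has distance $\min\{N,a+b-1\}$ from some word of $\Ball_{b-1}(0)$, so $a+b\le D+1$. In the case of equality the top layers are cross-intersecting, and (T4) applies.

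Both consequences are clear if $a+b\le D$, so let $a+b=D+1$. The coefficient in \eqref{eq:hoffman} is at most $1$. Hence $\alpha+\beta\le1$, and (a) follows.

For (b), assume $a\ge b$ and put $\zeta=V(a-1)/V(a)$. Then $\zeta\ge V(b-1)/V(b)$ and $\zeta\ge z-o(1)$. Since $b\le N/2$, the coefficient in \eqref{eq:hoffman} is at most $\min\{1,a/(N-a)\}=\zeta+o(1)$. Thus
\begin{align*}
\frac{|X||Y|}{V(a)V(b)}&\le(\alpha+\zeta(1-\alpha))(\beta+\zeta(1-\beta))\\
&=\zeta+(1-\zeta)\bigl(\alpha\beta-\zeta(1-\alpha)(1-\beta)\bigr)\le\zeta+o(1).
\end{align*}
Finally, $\zeta V(a)V(b)=V(a-1)V(b)\le F_N(D)$.
\end{proof}

Applying (a) with $D=N-2$ and $Y=\overline{Q_N\setminus\Gamma X}$, when this set is nonempty, gives
\begin{equation}\label{eq:grow}
|\Gamma X|\ge V\bigl(V^{-1}(|X|)+1\bigr)\qquad(X\ne\varnothing).
\end{equation}

\begin{lemma}\label{lem:corner}
Let $0\le s\le r$ and $N\ge2r+2$. Suppose $X\cap\Ball_s(0)=\varnothing$, $Y\subseteq\Ball_r(0)$ and $\eta=|Y|/\binom Nr<1$. If all distances between $X$ and $\Ball_r(0)\setminus Y$ are at most $r+s$, then
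\[
|X|\le\frac r{N-r-1}\cdot\frac{|Y|}{1-\eta}.
\]
\end{lemma}

\begin{proof}
Assume $X\ne\varnothing$. Apply Lemma~\ref{lem:harper} to $\Ball_s(0)\cup X$ and $\Ball_r(0)\setminus Y$, with $D=r+s$. Here $b=r$, $\beta=1-\eta$ and $a\ge s+1$. Hence $a=s+1$, and \eqref{eq:hoffman} gives
\[
|X|=\alpha\binom N{s+1}\le\frac{(r+1)r}{(N-r-1)(N-r)}\cdot\frac\eta{1-\eta}\binom N{r+1}.
\]
This is the stated bound.
\end{proof}

\section{The optimal exponent}\label{sec:exp}

In this section $p<1/2$, so $z<1$.

\subsection{Removing two coordinates}

A \emph{system} of dimension $M$ is a quadruple $(A,B,l,l')$, where $A,B\subseteq Q_M$, the integers $l,l'$ satisfy $l+l'\le M-1$, and no distance between $A$ and $B$ lies in $[l,M-l']$. This interval contains at least two integers. If $A,B$ are nonempty, then $\max\{l,l'\}\ge1$.

Fix two coordinates. For $u\in Q_2$, let $A_u\subseteq Q_{M-2}$ be the section of $A$ on which these coordinates equal $u$. For $\sigma\in\{0,1\}$, let $A^\sigma_\cup$ and $A^\sigma_\cap$ be the union and intersection of the two sections with $|u|\equiv\sigma\pmod2$. The \emph{children} of the system are the following quadruples, over all choices of the two coordinates:
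\begin{enumerate}
\item[(I)] $(A_u,B_v,\ l-d(u,v),\ l'-2+d(u,v))$;
\item[(II)] $(A^\sigma_\cup,B^{1-\sigma}_\cup,\ l-1,\ l'-1)$;
\item[(III)] $(A^\sigma_\cup,B^\sigma_\cap,\ l-2,\ l'-2)$ and $(A^\sigma_\cap,B^\sigma_\cup,\ l-2,\ l'-2)$.
\end{enumerate}
Each is a system of dimension $M-2$. In (I) and (II), the forbidden interval is shifted by $d(u,v)$ and $1$, respectively. In (III), a distance $j$ in the child gives both $j$ and $j+2$ in the parent. So $j$ avoids $[l,M-l']\cup[l-2,M-l'-2]$, which contains every integer of $[l-2,M-l']$.

A \emph{profile} consists of nonnegative numbers $a_u$ ($u\in Q_2$) and $\alpha_\sigma,\alpha'_\sigma$ ($\sigma\in\{0,1\}$) with
\[
\alpha_\sigma+\alpha'_\sigma=\sum_{|u|\equiv\sigma}a_u,\qquad \alpha_\sigma\ge\max_{|u|\equiv\sigma}a_u.
\]
The measures of $A_u,A^\sigma_\cup,A^\sigma_\cap$ under any measure on $Q_{M-2}$ form a profile. A \emph{product profile} also satisfies $\sum a_u=1$ and $a_{00}a_{11}=a_{01}a_{10}$. For two profiles $(a,\alpha,\alpha')$ and $(b,\beta,\beta')$, put
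\[
\mu=\max_{u,v,\sigma}\bigl\{a_ub_v,\ z^{-1}\alpha_\sigma\beta_{1-\sigma},\ z^{-2}\alpha_\sigma\beta'_\sigma,\ z^{-2}\alpha'_\sigma\beta_\sigma\bigr\}.
\]

\begin{lemma}\label{lem:two}
For two product profiles, $\mu\ge q^4$. If equality holds, there are $c,c'\in Q_2$ of equal parity such that $a_u=q^2z^{d(u,c)}$ and $b_u=q^2z^{d(u,c')}$ for all $u$.
\end{lemma}

\begin{proof}
Put $L=1/z>1$ and $\Lambda=L+2+1/L=1/(pq)>4$. Multiply the second profile by $L^2/\mu$. Then
\[
a_ub_v\le L^2,\qquad\alpha_\sigma\beta_{1-\sigma}\le L,\qquad\alpha_\sigma\beta'_\sigma\le1,\qquad\alpha'_\sigma\beta_\sigma\le1.
\]
We must show that $T=(\sum a_u)(\sum b_v)=L^2/\mu$ is at most $\Lambda^2$. We will use
\begin{equation}\label{eq:elem}
\xi+\xi'\le L+\xi\xi'/L\qquad(0\le\xi,\xi'\le L).
\end{equation}
Let $s_\sigma=\alpha_\sigma\beta_\sigma$, so $s_0s_1\le L^2$. Flipping one coordinate in both profiles if necessary, assume $s_0\ge s_1$.

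\emph{Case 1: $s_1>1$.} We have $\alpha'_\sigma\le\alpha_\sigma/s_\sigma$ and $\beta'_\sigma\le\beta_\sigma/s_\sigma$. Expand $T$ and apply \eqref{eq:elem} to $\alpha_0\beta_1$ and $\alpha_1\beta_0$. This gives
\[
T\le\sum_{\sigma}\Bigl(s_\sigma+2+\frac1{s_\sigma}\Bigr)+\Bigl(1+\frac1{s_0}\Bigr)\Bigl(1+\frac1{s_1}\Bigr)\Bigl(L+\frac{s_0s_1}L\Bigr).
\]
The right side is a positive combination of monomials, among them $s_0$ and $s_1$. It is therefore strictly convex in $(\ln s_0,\ln s_1)$. This point lies in the triangle with vertices $(0,0)$, $(2\ln L,0)$, $(0,2\ln L)$, and is not a vertex. The values at the vertices are $4\Lambda,\Lambda^2,\Lambda^2$. Hence $T<\Lambda^2$.

\emph{Case 2: $s_1\le1$.} Let $x=\max\{a_{00},a_{11}\}$ and $y=\max\{a_{01},a_{10}\}$, and define $x',y'$ from $b$ in the same way. Put $w=\sqrt{xx'}$. Then $w\le L$, $xy'\le L$, $x'y\le L$ and $yy'\le1$. By \eqref{eq:elem},
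\[
(x+y)(x'+y')\le w^2+1+L+w^2/L=(1+L)(1+w^2/L).
\]
If $w\le1$, then $T\le4(x+y)(x'+y')\le4\Lambda<\Lambda^2$.

If $w>1$, the product condition gives $\sum a_u\le x+2y+y^2/x=(x+y)^2/x$, and likewise for $b$. So
\[
\sqrt T\le(1+L)(1/w+w/L)\le\Lambda,
\]
as $1<w\le L$. Equality requires $w=L$, $yy'=1$, $a_{01}=a_{10}$ and $b_{01}=b_{10}$. Then $xy'=x'y=L$, so $x/y=x'/y'=L$. Each of $a,b$ is therefore proportional to $(L,1,1,1/L)$ or its reverse, as claimed.
\end{proof}

\subsection{Removing correlations}

Put $\kappa=\sqrt N$; this value stays fixed when coordinates are removed. For $A\subseteq Q_M$ with $M\le N$, define
\[
\|A\|=\max_{h\in\mathbb R^M}e^{-\kappa\langle h,h\rangle/2}\sum_{x\in A}e^{\langle h,x\rangle}.
\]
Then $|A|\le\|A\|\le e^{\sqrt N/2}|A|$. For nonempty $A$, choose a maximiser $h$. Let $\nu_A$ be the probability measure on $A$ proportional to $e^{\langle h,x\rangle}$, and let $\Sigma$ be its covariance matrix.

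The logarithm of the maximised function has gradient $\mathbb E_{\nu_A}x-\kappa h$ and Hessian $\Sigma-\kappa I$ at $h$. Therefore
\begin{equation}\label{eq:tilt}
0\le h_i\le1/\kappa,\qquad\nu_A(x)\le e^{\sqrt N}/|A|,\qquad0\preceq\Sigma\preceq\kappa I.
\end{equation}
In particular, $\sum_{i,j}\Sigma_{ij}^2\le\kappa\operatorname{tr}\Sigma\le\kappa M/4$.

The \emph{potential} of a system of dimension $M$ is
\[
\Phi=\|A\|\,\|B\|\,z^{\max\{l,l'\}}q^{2M}.
\]
Suppose $A,B$ are nonempty and $N^{3/4}\le M\le N$. Call a pair of distinct coordinates \emph{good} if their covariance has absolute value at most $N^{-1/10}$ under both $\nu_A$ and $\nu_B$. By the bound on $\sum\Sigma_{ij}^2$, all but a fraction $O(N^{-1/20})$ of the pairs are good.

Fix a good pair $\{i,j\}$, and let $h'$ be $h$ with these coordinates deleted. For $S\subseteq Q_{M-2}$, put
\[
\omega(S)=\sum_{x\in S}e^{\langle h',x\rangle}\Big/\sum_{x\in A}e^{\langle h,x\rangle}.
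\]
Using $h'$ in the definition of $\|S\|$ gives $\|S\|\ge\omega(S)\|A\|$. Form the profile of $A$ using $\omega$, and form that of $B$ in the same way from its own maximiser. The list of children shows that
\begin{equation}\label{eq:child}
\text{some child has potential at least }q^{-4}\mu\,\Phi.
\end{equation}

By \eqref{eq:tilt}, $\omega(A_u)$ differs by $O(1/\kappa)$ from $\pi_u=\nu_A((x_i,x_j)=u)$. Also $\pi_{00}\pi_{11}-\pi_{01}\pi_{10}=\Sigma_{ij}$. Thus every limit point of these profiles, as $N\to\infty$, is a product profile. Lemma~\ref{lem:two} and compactness give $\mu\ge q^4-o(1)$, uniformly over systems and good pairs.

We may therefore pass repeatedly to a child, losing only a factor $1-o(1)$ each time, until the dimension $M$ is below $N^{3/4}$. The potential is then at most $4^Me^{\sqrt N}$. Hence
\begin{equation}\label{eq:Phi}
\Phi\le e^{o(N)}\quad\text{uniformly over all systems of dimension at most }N.
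\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
We may assume that $\max\{l,N-l\}/(2N)$ tends to some $p\in[1/4,1/2]$. If $p=1/2$, use $|A||B|\le4^N$. Otherwise apply \eqref{eq:Phi} to $(A,B,l,N-l-1)$, noting that $z^{2p}q^2=e^{-2H(p)}$.
\end{proof}

\subsection{Pairs that attain the exponent}

Call a set \emph{large} if its size is at least $e^{NH(p)-o(N)}$. Call it \emph{centred at $c$} if it is contained in $\Ball_{pN+o(N)}(c)$.

\begin{proposition}\label{prop:centre}
Suppose $A,B$ are large and $(A,B)$ skips $D=2pN+o(N)$. Along a subsequence, there are large sets $A'\subseteq A$ and $B'\subseteq B$ that are centred at the same word or, only if $p=1/4$, at antipodal words.
\end{proposition}

\begin{proof}
The system $(A,B,D+1,N-D-2)$ has potential at least $e^{-o(N)}$, because $p\ge1/4$. As long as possible, pass to a child whose potential is larger by a factor of at least $e^\delta$. If $\delta\to0$ slowly enough, \eqref{eq:Phi} shows that this stops after $o(N)$ steps.

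The final system $(A^*,B^*,l,l')$ has dimension $M=N-o(N)$, and
\[
l=2pN+o(N),\qquad l'=(1-2p)N+o(N),\qquad|A^*||B^*|\ge e^{2NH(p)-o(N)}.
\]
By \eqref{eq:child}, all its good pairs satisfy $\mu\le q^4+o(1)$. So every limit point of their profiles is an equality case of Lemma~\ref{lem:two}.

Let $c,c'$ be the coordinatewise majority words of $\nu_{A^*},\nu_{B^*}$. Uniformly over good pairs $\{i,j\}$, for large $N$,
\begin{gather*}
\nu_{A^*}(x_i\ne c_i)=p+o(1),\qquad\nu_{B^*}(x_i\ne c'_i)=p+o(1),\\
a_{c_ic_j}b_{c'_ic'_j}=q^4+o(1),\qquad c_i\oplus c'_i=c_j\oplus c'_j.
\end{gather*}
All but $o(N^2)$ pairs are good. Hence, along a subsequence, $d(c,c')$ is $o(N)$ or $M-o(N)$.

If $p>1/4$, then $l\ge l'+2$. A good pair on which $c$ and $c'$ differ would give a child of type (I) with parameters $(l-2,l')$. Its potential would be larger by a factor of at least $z^{-2}-o(1)$, contrary to the stopping rule. So in this case $d(c,c')=o(N)$.

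All but $o(N)$ coordinates belong to a good pair. Thus $d(x,c)$ has mean $pN+o(N)$ under $\nu_{A^*}$. By \eqref{eq:tilt}, its variance is at most $\kappa M=o(N^2)$. Chebyshev's inequality and \eqref{eq:tilt} give a subset of $A^*$ centred at $c$, of size at least $e^{-\sqrt N}|A^*|/2$. The same holds for $B^*$ and $c'$.

The product of the sizes of these two subsets is at least $e^{2NH(p)-o(N)}$. Each has size at most $e^{NH(p)+o(N)}$, so both are large. Finally, every word of $A^*$ or $B^*$ extends to a word of $A$ or $B$, respectively, and only $o(N)$ coordinates were removed.
\end{proof}

Call a weight $w$ \emph{$\eps$-remote} if $w\ge(p+\eps)N$ and, in the case $p=1/4$, also $w\le(q-\eps)N$.

\begin{corollary}\label{cor:remote}
Fix $\eps>0$. Suppose $(X,B)$ skips $D=2pN+o(N)$, the set $B$ is large and centred at $0$, and all weights in $X$ are $\eps$-remote. Then $|X|\le e^{NH(p)-\Omega(N)}$.
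\end{corollary}

\begin{proof}
Otherwise $X$ is large along a subsequence. Proposition~\ref{prop:centre} gives a large $B'\subseteq B$ centred at some $c$. It also gives a large subset of $X$ centred at $c$ or, if $p=1/4$, possibly at $\bar c$. We obtain a contradiction by showing that $|c|=o(N)$.

Let $\pi_i$ be the mean of $x_i$ on $B'$. Subadditivity of entropy gives $\sum H(\pi_i)\ge NH(p)-o(N)$, while $\sum\pi_i\le pN+o(N)$. Since $H'(p)>0$ and
\[
H(\pi)\le H(p)+H'(p)(\pi-p)-2(\pi-p)^2,
\]
we get $\sum(\pi_i-p)^2=o(N)$. The same argument after translation by $c$ gives $\sum_{i\in c}(\pi_i-q)^2=o(N)$. As $p\ne q$, it follows that $|c|=o(N)$.
\end{proof}

\section{Local pairs}\label{sec:local}

We now allow $p=1/2$ again. Call $(A,B)$ \emph{local} if either $p=1/2$, or all words of $A\cup B$ have weight at most $pN+o(N)$. Throughout this section $(A,B)$ is local and skips $D$, where $D=2pN+o(N)$ and $D\le N-1$. Its \emph{far set} and \emph{ratio} are
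\[
P=\{x\in A:d(x,y)>D\text{ for some }y\in B\},\qquad R=\frac{|A||B|}{F_N(D)}.
\]
Join two words of $P$ if their distance is at most $2$. Components below refer to this graph.

\begin{lemma}\label{lem:far}
\begin{enumerate}
\item[(a)] Every word within distance $2$ of $P$ has distance greater than $D$ from some word of $B$. In particular, if it belongs to $A$, it belongs to $P$.
\item[(b)] There is $\eps=o(1)$ with the following property. For each component $C$ there are $y_C\in B$ and $J_C\subseteq[N]$, with $|J_C|\ge N/5$, such that every $x\in C$ agrees with $y_C$ in at most $\eps N$ coordinates of $J_C$.
\item[(c)] $|P|\le o(1)\,|\Gamma P|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\in A$, $y\in B$ and $d(x,y)>D$, then $d(x,y)\ge D+3$. This proves (a). Following paths, it also gives a single $y_C\in B$ at distance greater than $D$ from every word of $C$.

If $p=1/2$, take $J_C=[N]$; the number of agreements is less than $N-D=o(N)$. Otherwise let $J_C$ be the support of $y_C$. For $x\in C$, we have $|y_C|\ge D-|x|\ge pN-o(N)$ and
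\[
2|x\cap y_C|=|x|+|y_C|-d(x,y_C)=o(N).
\]
This proves (b).

Each $x\in C$ has at least $(1/5-\eps)N$ neighbours with one more agreement with $y_C$ on $J_C$. Each such neighbour arises from at most $\eps N+1$ words of $C$. Thus $|C|\le o(1)|\Gamma C|$, uniformly in $C$. The sets $\Gamma C$ are disjoint, which gives (c).
\end{proof}

A \emph{minor} of $(A,B)$ is a pair of sets as in (I) or (II). It lies in $Q_{N-2}$ and skips $D-j$, where $j=d(u,v)$ in (I) and $j=1$ in (II). Its ratio is taken with denominator $F_{N-2}(D-j)$. Adding $j$ to a distance in the minor gives a distance between $A$ and $B$. If $D\le N-3$, minors satisfy the assumptions of this section.

\begin{lemma}\label{lem:stable}
Let $A,B$ be nonempty. Suppose that $D\ge N-2$, or that every minor has ratio at most $(1+o(1))R$. Then $|P|=o(|A|)$ and $R\le1+o(1)$.
\end{lemma}

\begin{proof}
The second conclusion follows from the first by applying Lemma~\ref{lem:harper}(b) to $(A\setminus P,B)$. If $D\ge N-2$, then $P$ is empty. So assume the condition on minors.

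We need an elementary fact. Suppose nonnegative numbers satisfy $a_ub_v\le\gamma z^{|u-v|}$ for $u,v\in\{0,1\}$, where $\gamma>0$. Then
\begin{equation}\label{eq:one}
(a_0+a_1)(b_0+b_1)\le\gamma(1+z)^2=\gamma q^{-2},
\end{equation}
with equality only if $a_1/a_0=b_1/b_0\in\{z,1/z\}$. Indeed, for $\gamma=1$ we have $a_0b_0+a_1b_1\le1+a_0b_0a_1b_1\le1+z^2$. Equality in \eqref{eq:one} requires $a_0b_1=a_1b_0=z$, and that one of $a_0b_0,a_1b_1$ is $1$.

Choose any sequence of pairs of coordinates. Let $(a,b)$ be a limit point of their distributions under the uniform measures on $A$ and $B$. The hypothesis and \eqref{eq:F} give $a_ub_v\le q^4z^{d(u,v)}$ for $u,v\in Q_2$. Apply \eqref{eq:one} to the second coordinate, and then to the first. The result is $1\le1$, so the last application is an equality.

After flipping the first coordinate if necessary, both first marginals are therefore $(q,p)$. The applications to the second coordinate are then equalities when the two first coordinates are $(0,0)$, $(0,1)$ or $(1,0)$. It follows that $a=b$ is a product distribution whose coordinate means lie in $\{p,q\}$.

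Let $c$ be a coordinatewise majority word of $A$. Index sections by the values of $(x_i\oplus c_i,x_j\oplus c_j)$. We have shown that, uniformly in $i\ne j$, the four sections of each of $A,B$ have relative sizes $(q^2,pq,pq,p^2)+o(1)$. A minor of type (II) gives
\[
|A_{01}\cup A_{10}|\,|B_{00}|\le(q^4z+o(1))|A||B|.
\]
Thus $|A_{01}\cup A_{10}|\le(pq+o(1))|A|$, and so $|A_{01}\triangle A_{10}|=o(|A|)$.

A \emph{swap} is a pair $(x,\{i,j\})$, with $x\in A$, such that $x$ differs from $c$ in exactly one of $i,j$. Its result is $x$ with both coordinates flipped. By the last estimate, only $o(N^2|A|)$ swaps have their result outside $A$.

Call a swap \emph{special} if $x$ lies in a component $C$ of $P$ and $\{i,j\}$ meets $J_C$. If its result lies in $A$, it lies in $C$. Moreover, $x$ or the result agrees with $y_C$ at a coordinate of $\{i,j\}\cap J_C$. By Lemma~\ref{lem:far}(b), at most $2\eps N^2|P|$ special swaps have their result in $A$. Hence there are $o(N^2|A|)$ special swaps in all.

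By the estimates on sections and Chebyshev's inequality, all but $o(|A|)$ words of $A$ satisfy $N/5\le d(x,c)\le4N/5$. Each such word in $P$ has at least $\frac12(N/5)^2$ special swaps. Therefore $|P|=o(|A|)$.
\end{proof}

\begin{proposition}\label{prop:local}
We have $R\le1+o(1)$. If $R\ge1-o(1)$, then $|P|=o(|A|)$.
\end{proposition}

\begin{proof}
For the first assertion, assume $R\ge1$. By locality, all distances between $A$ and $B$ are at most $D+\Delta$, for a positive integer $\Delta=o(N)$.

Consider a pair $(A',B')$ obtained by taking at most $N/100$ successive minors, with parameters $N',D'$. Its distances are at most $D'+\Delta$, so
\[
|A'||B'|\le4F_{N'}(D'+\Delta+1).
\]
This follows from Lemma~\ref{lem:harper}(a) if $D'+\Delta<N'$, and from $4^{N'}\le4F_{N'}(N')$ otherwise. Now $D'\ge2N/5$, and $V_{N'}(a+1)\le6V_{N'}(a)$ when $a+1\ge N/5$. Hence the ratio of $(A',B')$ is at most $4\cdot6^{\Delta+1}$.

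Put $\delta=\sqrt{\Delta/N}$. While the current parameters satisfy $D'\le N'-3$, pass to a minor whose ratio is larger by a factor of at least $e^\delta$, if there is one. This stops after $O(\Delta/\delta)=o(N)$ steps. The final pair is local and satisfies the hypotheses of Lemma~\ref{lem:stable}. Its ratio is at least $R$ and at most $1+o(1)$.

For the second assertion we may assume $D\le N-3$. By the first assertion, every minor has ratio at most $1+o(1)\le(1+o(1))R$. Apply Lemma~\ref{lem:stable}.
\end{proof}

\section{Stability in Kleitman's theorem}

\begin{lemma}\label{lem:kleitman}
Let $p<1/2$ and $r=pN+o(N)$. If $S\subseteq Q_N$ has diameter at most $2r$ and size $(1-o(1))V(r)$, then $|\Ball_r(c)\setminus S|=o(V(r))$ for some $c$.
\end{lemma}

\begin{proof}
Write $|S|=(1-\eta)V(r)$, fix $\theta\in(z,1)$, and put $\eta'=\eta/(1-\theta)$. Consider sets $T$ of size $|S|$ and diameter at most $2r$. The \emph{defect} of $T$ is $\min_c|\Ball_r(c)\setminus T|/V(r)$. It is at most $\eta'$ whenever some ball $K$ of radius $r$ satisfies
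\begin{equation}\label{eq:trade}
|T\setminus K|\le\theta|K\setminus T|.
\end{equation}
Lemma~\ref{lem:corner}, with $s=r$, gives \eqref{eq:trade} if $|K\setminus T|\le\eta_0V(r)$, for a constant $\eta_0>0$ and large $N$. Thus a defect of at most $\eta_0$ is automatically at most $\eta'$.

Down-compression in a coordinate replaces the sections $T_0,T_1$ by $T_0\cup T_1,T_0\cap T_1$. It preserves size and does not increase diameter \cite{Kl}. Compressing $S$ once in each coordinate gives a down-set $S^*$, in which $|x\cup y|\le2r$ for all $x,y$.

For $0\le j<r$, take the complements of the words of weight $r+1+j$ in $S^*$. Any two share at least $N-2r$ elements, and none of their subsets of size $r-j$ belongs to $S^*$. By (T3), the number of these subsets is at least the number of complements multiplied by
\[
\frac{N-r-1-j}{r-j}\ge\frac1\theta.
\]
Summing over $j$ gives \eqref{eq:trade} for $S^*$ and $\Ball_r(0)$. So $S^*$ has defect at most $\eta'$.

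It remains to undo the compressions one at a time. Suppose a compression of $T$ has defect at most $\eta'$. Then, for some $c\in Q_{N-1}$, each of
\[
\Ball_r(c)\setminus(T_0\cup T_1),\qquad\Ball_{r-1}(c)\setminus(T_0\cap T_1)
\]
has size at most $\eta'V(r)$. Translate so that $c=0$. Let $\alpha,\beta$ be the densities of $T_0,T_1$ in layer $r$ of $Q_{N-1}$. This layer has size $\Theta(V(r))$, so $\alpha+\beta\ge1-O(\eta')$.

The two families in this layer are cross-intersecting, since $T$ has diameter at most $2r$. By (T4),
\[
\alpha\beta\le\theta^2(1-\alpha)(1-\beta)\le\theta^2\alpha\beta+O(\eta').
\]
Hence $\alpha\beta=O(\eta')$ and $\max\{\alpha,\beta\}\ge1-O(\eta')$. One of the centres $(c,0),(c,1)$ now shows that $T$ has defect $O(\eta')$. This is at most $\eta_0$, so the defect is at most $\eta'$. By induction the same holds for $S$.
\end{proof}

\section{The exact result}

Put $N=n-1$, $r=k-1$ and $r'=N-3r-3$. Words of opposite parity are never at distance $2k$, and
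\[
d(\iota_\sigma x,\iota_\sigma y)=2\lceil d(x,y)/2\rceil.
\]
So, as in \cite{JY}, a code avoids $2k$ if and only if, for each of its two preimages $A$ under $\iota_0,\iota_1$, the pair $(A,A)$ skips $2r$.

In Theorem~\ref{thm:main} we have $2r+2\le N\le4r+3$, and hence $r'\le r$. Also $I(c)=\Ball_r(c)\cup\Ball_{r'}(\bar c)$. Distances within either ball are at most $2r$, and distances between them are at least $2r+3$. Thus $I(c)$ is admissible and has size $V(r)+V(r')$. Theorem~\ref{thm:main} therefore follows from the next statement.

\begin{theorem}
Let $N$ be sufficiently large and $2r+2\le N\le4r+3$. If $(A,A)$ skips $2r$ and $|A|\ge V(r)+V(r')$, then $A=I(c)$ for some $c$.
\end{theorem}

\begin{proof}
Take a sequence of counterexamples with $N\to\infty$ and $r/N\to p\in[1/4,1/2]$.

\medskip\noindent\textbf{The case $p=1/2$.}
Here $r'<0$ and $(A,A)$ is local. Let $P$ be its far set and put $S=A\setminus P$. By Proposition~\ref{prop:local} and (T1),
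\[
|S|=V(r-\tau)=(1-o(1))V(r)\qquad\text{for some real }\tau\ge0.
\]
All distances between $S$ and $\Gamma A$ are at most $2r+1\le N-1$. So Lemma~\ref{lem:harper}(a) gives $|\Gamma A|\le V(r+1+\tau)$. By Lemma~\ref{lem:far}(a), $\Gamma S$ and $\Gamma P$ are disjoint. Using \eqref{eq:grow} and $|A|\ge V(r)$, we obtain
\begin{equation}\label{eq:slopes}
|\Gamma P|\le V(r+1+\tau)-V(r+1-\tau),\qquad|P|\ge V(r)-V(r-\tau).
\end{equation}

Suppose $\tau>0$, and put $j=r+1-\lceil\tau\rceil$. The slopes of $V$ on $[r-\tau,r]$ are at least $\binom Nj$. Its slopes on $[r+1-\tau,r+1+\tau]$ have the form $\binom Ni$ with $j\le i\le2r+2-j$. By log-concavity, $\binom Ni/V(i)$ is nonincreasing, and for these $i$,
\[
\binom Ni\Big/\binom Nj\le\frac{V(2r+2-j)}{V(j)}\le\frac{V(r+1)^2}{V(j)^2}=1+o(1).
\]
The last step uses $V(j)\ge|S|$ and \eqref{eq:ratio}. Now \eqref{eq:slopes} gives $P\ne\varnothing$ and $|\Gamma P|\le(2+o(1))|P|$, contradicting Lemma~\ref{lem:far}(c).

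So $\tau=0$, and \eqref{eq:slopes} gives $P=\varnothing$. By (T1), $A$ is a ball of radius $r$, and is not a counterexample.

\medskip\noindent\textbf{The case $p<1/2$.}

\smallskip\emph{Step 1: $A$ contains almost all of a ball.}
By Proposition~\ref{prop:centre}, after a translation $A$ has a large subset centred at $0$. By Corollary~\ref{cor:remote}, for each fixed $\eps>0$ only $o(V(r))$ words of $A$ have $\eps$-remote weight. This remains true if $\eps\to0$ slowly enough.

Let $A^+$ consist of the words of $A$ of weight less than $(p+\eps)N$. If $p>1/4$, then $|A^+|\ge(1-o(1))V(r)$.

If $p=1/4$, also let $A^-$ consist of the antipodes of the words of $A$ of weight greater than $(q-\eps)N$. The pair $(A^+,A^-)$ is local and skips $N-2r-3=r+r'$. Pass to a subsequence on which $r-r'$ is constant or tends to infinity, and put $\lambda=\lim z^{r-r'}$. By \eqref{eq:ratio}, both $V(r')/V(r)$ and $F_N(r+r')/V(r)^2$ tend to $\lambda$. For $x^\pm=|A^\pm|/V(r)$, the size assumption and Proposition~\ref{prop:local} give
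\[
x^++x^-\ge1+\lambda-o(1),\qquad x^+x^-\le\lambda+o(1).
\]
Thus $(1-x^+)(1-x^-)\le o(1)$. Replacing $A$ by $\bar A$ if necessary, we again have $|A^+|\ge(1-o(1))V(r)$.

Apply Proposition~\ref{prop:local} to $(A^+,A^+)$. Deleting the far set leaves a set of diameter at most $2r$ and size $(1-o(1))V(r)$. By Lemma~\ref{lem:kleitman}, after another translation,
\[
K=\Ball_r(0),\qquad Z=K\setminus A\qquad\text{satisfy}\qquad|Z|=o(V(r)).
\]
Put $X=A\setminus I(0)=\{x\in A:r<|x|\le3r+2\}$. Since $|A|\ge|I(0)|$ and $A\ne I(0)$,
\begin{equation}\label{eq:XZ}
X\ne\varnothing\qquad\text{and}\qquad|X|\ge|Z|.
\end{equation}

\emph{Step 2: remote layers.}
Let $X_w$ be a nonempty layer of $X$, of weight $w$, and put $j=\min\{r,2N-w-2r-1\}$. The distances between layers $w$ and $j$ run in steps of two from $w-j\le2r+2$ to $\min\{w+j,2N-w-j\}\ge2r+1$. So joining words at distance $2r+1$ or $2r+2$ gives a nonempty biregular graph between these layers. The neighbourhood $Z'$ of $X_w$ in this graph lies in $Z$, and
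\begin{equation}\label{eq:bireg}
0<\xi:=|X_w|\Big/\binom Nw\le\zeta:=|Z'|\Big/\binom Nj.
\end{equation}
In particular, $Z\ne\varnothing$.

Fix $\eps>0$. We claim that $|X_w|\le e^{-\Omega(N)}|Z|$, uniformly over $\eps$-remote $w$. Otherwise, along a subsequence, some such layer has $|X_w|\ge e^{-o(N)}|Z|$. Then \eqref{eq:bireg} gives $\binom Nw\ge e^{-o(N)}\binom Nj$. If $j<r$, however, then $j=(N-w)+(N-2r-1)$, and
\[
\binom Nj\Big/\binom Nw\ge\Bigl(\frac{N-r}r\Bigr)^{N-2r-1}=e^{\Omega(N)}.
\]
Hence $j=r$, and so $\zeta=o(1)$.

Choose $g=\lfloor1/(2\zeta)\rfloor$ independent uniformly random permutations of the coordinates. Let $X'$ be the union of the corresponding images of $X_w$. Let $B$ be layer $r$ with the corresponding images of $Z'$ removed. Then $(X',B)$ skips $2r$, and $|B|\ge\frac12\binom Nr$. Since $g\xi\le1/2$,
\[
\mathbb E|X'|=\bigl(1-(1-\xi)^g\bigr)\binom Nw\ge\frac g2|X_w|\ge e^{-o(N)}\binom Nr.
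\]
So $X'$ is large for some choice of permutations. This contradicts Corollary~\ref{cor:remote} and proves the claim.

Sum over $w$, and let $\eps\to0$ slowly enough. Only $o(|Z|)$ words of $X$ then have $\eps$-remote weight.

\smallskip\emph{Step 3: the remaining layers.}
Let $X^+$ consist of the words of $X$ of weight less than $(p+\eps)N$. If $p=1/4$, let $X^-$ consist of the antipodes of the words of $X$ of weight greater than $(q-\eps)N$. Let $(W,s)$ be $(X^+,r)$ or, when $p=1/4$, $(X^-,r')$. In either case $W\cap\Ball_s(0)=\varnothing$, and $(A\cap K,W)$ is a local pair that skips $r+s=2pN+o(N)$. Put
\[
Y=\{x\in K:d(x,y)>r+s\text{ for some }y\in W\}.
\]
The far set of this pair is $P=Y\setminus Z$.

By Lemma~\ref{lem:far}(a), every word of $K$ within distance $2$ of $P$ lies in $Y$. Thus $\Gamma P\cap K\subseteq Y$. Also, each word of $\Gamma P\setminus K$ has weight $r+1$, and all its lower neighbours lie in $Y$. Counting edges gives
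\[
|\Gamma P|\le\Bigl(1+\frac{N-r}{r+1}\Bigr)|Y|=O(|Y|).
\]
By Lemma~\ref{lem:far}(c), $|P|\le o(1)|Y|$. Since $|Y|\le|P|+|Z|$, we obtain $|Y|\le(1+o(1))|Z|=o\bigl(\binom Nr\bigr)$. Lemma~\ref{lem:corner} now gives
\[
|W|\le(z+o(1))|Z|.
\]

If $p>1/4$, Steps 2 and 3 give $|X|\le(z+o(1))|Z|$, where $z<1$. If $p=1/4$, then $z=1/3$, and they give $|X|\le(2/3+o(1))|Z|$. Both contradict \eqref{eq:XZ}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (b) is the case $n=4k$ of Theorem~\ref{thm:main}. In (a), the condition $n\ge3t-3$ is equivalent to $n\le3k$. In this range the second term in Theorem~\ref{thm:main} vanishes.

If $n>3k$, add the all-one word to $\Ball_{k-1}(0)\subseteq Q_{n-1}$. Its distance from the ball is $n-k>2k$. Lifting this set by $\iota_0$ and $\iota_1$ gives $m(n,2k)\ge2V_{n-1}(k-1)+2$.
\end{proof}

\end{document}
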